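# The gap to the Moore bound tends to infinity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a graph of minimum degree $d\ge3$ and girth $g\ge7$ either attains the Moore bound $M$ or exceeds it by at least $(\log M)^c$, provided $M$ is large. Here $c>0$ is an absolute constant. The same gap holds below the Moore bound for diameter at least 3, and below the bipartite Moore bound for diameter at least 4. In particular, for every fixed degree the excess of cages tends to infinity with the girth.

## 1. Introduction

Let $d\ge3$, $q=d-1$ and $k\ge3$, and put
$$M_1=1+d(1+q+\dots+q^{k-1}),\qquad M_0=2(1+q+\dots+q^k).$$
The Moore bounds for a graph on $n$ vertices are as follows.

| Type | Hypothesis | Bound |
|---|---|---|
| $G_1$ | minimum degree $\ge d$, girth $\ge 2k+1$ | $n\ge M_1$ |
| $G_0$ | minimum degree $\ge d$, girth $\ge 2k+2$ | $n\ge M_0$ |
| $D_1$ | maximum degree $\le d$, diameter $\le k$ | $n\le M_1$ |
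| $D_0$ | bipartite, maximum degree $\le d$, diameter $\le k+1$ | $n\le M_0$ |

Write $M$ for the relevant bound. The *gap* $e=|n-M|$ is called the excess in the girth problems and the defect in the diameter problems.

**Previous results.** Gap 0 is impossible, except for incidence graphs of generalized quadrangles and hexagons, which have types $G_0,D_0$ with $k\in\{3,5\}$ [3, 11, 13, 18]. Gap 1 is impossible in types $G_1,D_1$ [4]. Other small gaps are studied in [1, 7, 14, 15, 16]. Biggs [6] showed that the excess of vertex-transitive graphs is unbounded.

Bollobás [8] and Bermond and Bollobás [5] asked whether the least excess and the least defect are bounded by an absolute constant. Garbe [17] recently showed that they are not. He proved that the excess is $\Omega(d)$ for girth 7 and $\Omega(d^{3/5})$ for girth 11, and that the defect is $\Omega(d^{1/2})$ for diameter 3 and $\Omega(d^{3/10})$ for diameter 5. In the other direction, the least defect is $o(M_1)$ for fixed $k$ [9].

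To my knowledge, no unbounded lower bound was known for any other girth or diameter, or for any fixed degree. Eze and Jajcay [12, BB2 and BB3] ask whether, for fixed degree, the excess is bounded for all girths, or at least for infinitely many.

**Theorem 1.** *There are absolute constants $c,C>0$ such that, for all $d\ge3$ and $k\ge3$ with $M\ge C$, every graph of one of the four types satisfies*
$$e=0\qquad\text{or}\qquad e\ge(\log M)^c .$$

Together with the classification of gap 0, this gives the following.

**Corollary 2.** *Let $d\ge 3$. The implied constants below are absolute.*

1. *Every $d$-regular graph of girth $g\ge7$ has excess $\Omega((g\log d)^c)$, unless it is the incidence graph of a generalized quadrangle or hexagon.*
2. *Every graph of maximum degree $d$ and diameter $k\ge3$ has defect $\Omega((k\log d)^c)$.*
3. *For each $e\ge1$, only finitely many graphs of the four types have gap $e$, over all $d,k\ge3$ together.*

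So BB2 and BB3 have negative answers for every degree. Also, the nonexistence conjectures for defect 2 with degree and diameter at least 4 [14], and for bipartite defect 4 with diameter at least 5 [15], have at most finitely many exceptions. Garbe's bounds remain stronger in the four cases he treats. We do not compute $c$.

**Method.** The starting point is the device that van Dam and Omidi [10] use for strongly walk-regular digraphs, which goes back to [18]. A condition on walk counts says that a polynomial $H(A)$ in the adjacency matrix is a multiple of the all-ones matrix. The nontrivial eigenvalues are then roots of $H$, and their location and integrality restrict the graph.

Here the identity holds only up to a sparse error matrix $E$, so the eigenvalues lie in $k$ tiny clusters, as in [17]. The main new step (Section 3) shows that $E$ is essentially a sum of local isometries multiplied by polynomials in $A$. Hence a single integer polynomial matrix describes the spectrum inside all the clusters. We then find one algebraic curve that carries a fixed proportion of almost every cluster. The clusters have unequal sizes, and this contradicts the integrality of discriminants and resultants.

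This use of discriminants goes back to Schur and Fekete. Comparing multiplicities of conjugate eigenvalues is the method of [2, 3]. Lemma 8 is a version of an argument of Lück [19].

We use these classical facts.

- **Markov and Bernstein.** If $p$ has degree $m$ and $|p|\le1$ on $[-1,1]$, then $|p'|\le m^2$ there, and $\varphi\mapsto p(\cos\varphi)$ is $m$-Lipschitz.
- **Jackson.** A 1-Lipschitz function on $[-b,b]$ is uniformly within $O(b/m)$ of a polynomial of degree at most $m$.
- **Capacity of an interval.** Every probability measure $\nu$ on $[-2\sqrt q,2\sqrt q]$ has $\iint\log|z-z'|\,d\nu\,d\nu\le\log\sqrt q$. Also $\frac1\pi\int_0^\pi\log|2\sqrt q\cos\varphi-\zeta|\,d\varphi\ge\log\sqrt q$ for all $\zeta\in\mathbb C$.

## 2. The walk identity and the clusters

Suppose Theorem 1 is false. Then there is a sequence of graphs $X$ with $M\to\infty$ and $1\le e\le(\log M)^{o(1)}$. Passing to a subsequence, we assume that all have the same type $G_\varepsilon$ or $D_\varepsilon$, and that each of $k$ and $q$ is either constant or tends to infinity.

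Asymptotic notation refers to this sequence and is uniform in all other indices. Assertions are made for all sufficiently late terms. Put $\Lambda=\log n$. Since $n\asymp q^k$, we have $\Lambda\sim k\log q$.

Let $\partial$ denote distance and $B(x,\ell)$ a ball. Let $A$ be the adjacency matrix, and let $A_j$ count non-backtracking walks of length $j$. Define
$$U_0=1,\quad U_1=z,\quad U_{j+1}=zU_j-qU_{j-1},\qquad H=U_k+\varepsilon U_{k-1}.$$
Then $U_j(2\sqrt q\cos\varphi)=q^{j/2}\sin((j+1)\varphi)/\sin\varphi$ and $U_j(d)=1+q+\dots+q^j$.

Put $F_j=U_j-U_{j-2}$, where $U_{-1}=U_{-2}=0$. In a $d$-regular graph,
$$A_j=F_j(A),\qquad U_j(A)=A_j+A_{j-2}+\cdots .$$
The polynomial $F_j(2\sqrt q\,t)$ is a nonnegative combination of Chebyshev polynomials of the first kind in $t$. Hence
$$|F_j(z)|\le F_j(d)\qquad(-d\le z\le d).\tag{1}$$

Let $\Theta$ be the set of eigenvalues of $A$ other than $\pm d$.

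**Lemma 3.** *The graph $X$ is connected and $d$-regular. There are a sign $s$ and a symmetric nonnegative integer matrix $E$, commuting with $A$ and with constant row sum $b\in[1,e]$, such that $E$ acts as $sH(\theta)$ on the eigenspace of each $\theta\in\Theta$. Put $D=\lfloor2\log_qb\rfloor$. Then:*

1. *the girth is at least $3k/2$;*
2. *$E(x,y)=0$ whenever $\partial(x,y)\le D$;*
3. *all entries of $A_j$ are at most $3b$ for $j<k$.*

Note that $b=\Lambda^{o(1)}$ and $D/k\le\Lambda^{-1+o(1)}$. In particular $D=0$ if $k$ is constant.

*Proof.* In the girth types each component has at least $M$ vertices, so $X$ is connected. If a vertex had degree different from $d$, the Moore count from that vertex, or from an edge containing it, would give $e\ge q^{k-1}$. So $X$ is regular.

We claim that $X$ is bipartite in type $G_0$. Let $Y_x$ be the set of vertices whose distance from $x$ is at most $k$ and congruent to $k$ modulo 2. Then $|Y_x|=M/2$, and $Y_x\cap Y_{x'}=\emptyset$ for adjacent $x,x'$. Hence $|Y_x\setminus Y_{x''}|\le e$ whenever $x,x''$ have a common neighbour. Balls of radius $k$ have more than $n/2$ vertices, so the diameter is at most $2k$. A shortest odd cycle would therefore have length at most $4k+1$. Going round it in steps of two gives $M/2\le2ke$, which is false.

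Let $K$ be the all-ones matrix if $\varepsilon=1$. If $\varepsilon=0$, let $K$ be the indicator matrix of $\partial(x,y)\equiv k\pmod 2$. Define $E$ by
$$H(A)=K+sE,$$
with $s=-1$ in the girth types and $s=1$ in the diameter types. The hypotheses give $E\ge0$, with row sum $e$ if $\varepsilon=1$ and $e/2$ if $\varepsilon=0$. The matrix $K$ commutes with $A$ and vanishes on the eigenspaces belonging to $\Theta$.

Statements 1–3 are immediate in the girth types. In the diameter types, let $g$ be the girth and $t=\lceil g/2\rceil$. If $t<k$, split a shortest cycle into two paths of length at most $t$ with the same ends. They have at least $(d-2)q^{k-t-1}$ common non-backtracking continuations of length $k-t$, each contributing to the same row sum of $E$. Thus $q^{k-t}\le2b$. This gives $t\ge k-o(k)$ and proves 1.

A violation of 2 would give a cycle of length at most $k+D$, contradicting 1. Finally, non-backtracking walks of length less than $t$ are determined by their ends. So for $t\le j<k$ the entries of $A_j$ are at most $dq^{k-t-1}\le3b$. ∎

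**Lemma 4.** *The roots of $H$ are $\theta_i=2\sqrt q\cos\varphi_i$, $1\le i\le k$, where*
$$i\pi\le(k+1)\varphi_i\le i\pi+\arcsin(q^{-1/2})\le(i+\tfrac14)\pi .$$
*Every $\theta\in\Theta$ is within $\omega:=kb\,q^{-(k-1)/2}=\sqrt q\,n^{-1/2+o(1)}$ of some $\theta_i$.*

*Proof.* We have
$$H(2\sqrt q\cos\varphi)\sin\varphi=q^{k/2}\operatorname{Im}\big[\mathrm e^{\mathrm i(k+1)\varphi}(1+\varepsilon q^{-1/2}\mathrm e^{-\mathrm i\varphi})\big].$$
For $0\le\varphi\le\pi$, the last factor has argument in $[-\arcsin q^{-1/2},0]$. The intermediate value theorem gives the $k$ roots.

Define
$$\sigma_i^{-1}=\sum_{j<k}q^{-j}U_j(\theta_i)^2=\sum_{j=1}^k\frac{\sin^2j\varphi_i}{\sin^2\varphi_i},\qquad \ell_i(z)=\sigma_i\sum_{j<k}q^{-j}U_j(\theta_i)U_j(z).\tag{2}$$
The Christoffel–Darboux identity reads
$$(z-z')\sum_{j<k}q^{-j}U_j(z)U_j(z')=q^{1-k}\big(H(z)U_{k-1}(z')-U_{k-1}(z)H(z')\big).$$
It shows that $\ell_i$ is 1 at $\theta_i$ and 0 at the other roots. It also gives $H'(\theta_i)U_{k-1}(\theta_i)=q^{k-1}/\sigma_i$.

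Since $U_{k-1}(\theta_i)^2\le q^{k-1}/\sigma_i$ and $\sigma_i\le1$, we get $|H'(\theta_i)|\ge q^{(k-1)/2}$. The last assertion now follows from $|H(\theta)|\le b$ and
$$\frac1{H(z)}=\sum_i\frac1{H'(\theta_i)(z-\theta_i)}.\qquad∎$$

The roots are at distance $\Omega(\sqrt q/k^2)$ from each other and from $\pm2\sqrt q$. So $\Theta$ splits into disjoint *clusters* $\Theta_1,\dots,\Theta_k$, all contained in $[-2\sqrt q,2\sqrt q]$.

## 3. The structure of the error matrix

**Proposition 5.** *There are a constant $\kappa>0$ and symmetric nonnegative integer matrices $E_0,\dots,E_D$ with $\sum_jE_jA_j\le E$ entrywise such that, writing $Q(z)=\sum_jF_j(z)E_j$:*

*(a) the entries of $E-\sum_jE_jA_j$ sum to at most $n^{1-\kappa}$;*

*(b) $|\operatorname{tr}(Q(z)^mA_j)|\le q^{j/2}n^{1-\kappa}$ for $z\in[-d,d]$, $0\le m\le\sqrt\Lambda$ and $1\le j<k$.*

By (1), the inequality $\sum E_jA_j\le E$ implies that $Q(z)$ has absolute row sums at most $b$ for $z\in[-d,d]$. Consequently
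$$\|Q(z)\|\le b,\qquad\|E_j\|\le b/F_j(d),\qquad|\operatorname{tr}(Q(z)^mA_j)|\le3b^{m+1}n\quad(j<k).\tag{3}$$
We repeatedly use that $b^{O(\sqrt\Lambda)}=n^{o(1)}$.

*Proof.* If $k$ is constant, take $E_0=E$. Then (b) follows from (3), since $q\asymp n^{1/k}$.

Assume now that $k\to\infty$, and put $L=\lfloor k/200\rfloor$. Then $D=o(L)$, $q^L=n^{1/200+o(1)}$, and the girth is at least $300L$. So every non-backtracking walk of length less than $150L$ is the unique geodesic between its ends. Call $y$ an *$E$-neighbour* of $x$ if $E(x,y)>0$.

**Step 1: a gap in distances.** For a matrix $C$ and a non-backtracking walk $w=(x_0,\dots,x_j)$ with $j\ge1$, put
$$\nabla C(w)=C(x_1,x_j)-C(x_0,x_{j-1}).$$
The equation $(AC)(x_0,x_j)=(CA)(x_0,x_j)$ says that
$$\nabla C(w)=\sum_{x_{j+1}}C(x_0,x_{j+1})-\sum_{x_{-1}}C(x_{-1},x_j),$$
where the sums run over the $q$ extensions at each end. Equivalently,
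$$q\,\nabla C(w)=\sum_{w'}\nabla C(w'),\tag{4}$$
where $w'$ runs over the $q^2$ extensions of $w$ by one step at both ends.

Take $C=E^2$, and let $S_j$ be the sum of $|\nabla C(w)|$ over non-backtracking walks of length $j$. By (4), $S_j\le S_{j+2}/q$. Since $C$ has row sums $b^2$, we have $S_j\le2qb^2n$ for $2\le j\le131L$. Therefore $S_j\le2b^2nq^{1-50L}$ for $1\le j\le31L$.

Let $W$ be the set of vertices lying on a walk of length at most $31L$ with $\nabla C\neq0$. By integrality, $|W|\le nq^{-49L}$. We claim:

> $(*)$ If $y\notin W$, the vertices $y,y'$ have a common $E$-neighbour, and $\partial(y,y')\le30L$, then $\partial(y,y')\le D$.

Let $y'=x_0,\dots,x_j=y$ be the geodesic, with $j\ge1$. Extend it to $x_{2j}$ in any of $q^j$ ways. Every subwalk of length $j+1$ contains $y$, so $\nabla C$ vanishes on it. Hence $C(y,x_{2j})=C(y',y)>0$. The $q^j$ endpoints are distinct, so $q^j\le b^2$. This proves $(*)$.

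Call $x$ *good* if neither $x$ nor any of its $E$-neighbours is within distance $7L$ of $W$. At most $3(b+1)q^{7L}|W|\le nq^{-L}$ vertices are not good.

**Step 2: local isometries.** Call a pair $(x,\bar x)$ *$\ell$-aligned* if there are an isomorphism $\gamma:B(x,\ell)\to B(\bar x,\ell)$ with $\gamma x=\bar x$, and a nonzero sequence $(a_j)$ with $a_j=0$ for $j>D$, such that
$$E(u,\gamma v)=a_{\partial(u,v)}\qquad\text{for all }u,v\in B(x,\ell).$$

*Claim. If $x_0$ is good and $E(x_0,y_0)>0$, then $(x_0,\bar x)$ is $2L$-aligned for some $\bar x\in B(y_0,D)$.*

The balls $T=B(x_0,7L)$ and $T'=B(y_0,7L)$ are trees disjoint from $W$. For $x\in T$, let $\Gamma_x$ be its set of $E$-neighbours in $T'$. For $y\in T'$, let $\Gamma^y$ be its set of $E$-neighbours in $T$. By $(*)$, all these sets have diameter at most $D$.

The identity $EA_j=A_jE$ gives an exchange rule for $j\le14L$: the vertex $x$ has an $E$-neighbour at distance $j$ from $y$ if and only if $y$ has an $E$-neighbour at distance $j$ from $x$. In particular, $\Gamma_x$ contains a vertex at distance $\partial(x,x_0)$ from $y_0$. Likewise $\Gamma^y$ contains a vertex at distance $\partial(y,y_0)$ from $x_0$.

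Let $x\in B(x_0,6L)$ and $y\in B(y_0,6L)$. If $y'\in\Gamma_x$, the rule gives an $E$-neighbour $x'$ of $y$ with $\partial(x,x')=\partial(y,y')\le13L$. This $x'$ is within $25L$ of a vertex of $\Gamma^y\cap B(x_0,6L)$, and hence within $D$ of it by $(*)$. So $x'\in\Gamma^y$. With the symmetric argument, this gives
$$\max_{y'\in\Gamma_x}\partial(y,y')=\max_{x'\in\Gamma^y}\partial(x,x').$$

View $T$ and $T'$ as metric trees. A nonempty finite set in a tree has a centre $c$ and a radius $r$, namely the midpoint and half the length of a longest path between its points. Its greatest distance from any point $p$ is $\partial(p,c)+r$. With the evident notation for the centres and radii of $\Gamma_x$ and $\Gamma^y$, we obtain
$$\partial(y,c_x)+r_x=\partial(x,c^y)+r^y .$$
Subtracting two such equations, for distinct $x,x'\in B(x_0,4L)$, gives
$$\partial(y,c_{x'})-\partial(y,c_x)+r_{x'}-r_x=\partial(x',c^y)-\partial(x,c^y).\tag{5}$$

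We maximize both sides over vertices $y\in B(y_0,6L)$. The left side has maximum $\partial(c_x,c_{x'})+r_{x'}-r_x$. It is attained at $y=c_x$, or at a suitable end of the edge whose midpoint is $c_x$.

The right side has maximum $\partial(x,x')$. To attain it, continue the geodesic from $x'$ to $x$ by $D$ steps to a vertex $x''$, and choose $y\in\Gamma_{x''}\cap B(y_0,5L)$. Then $\partial(x'',c^y)\le D/2$, so $x$ lies between $x'$ and $c^y$.

Thus $\partial(c_x,c_{x'})+r_{x'}-r_x=\partial(x,x')$. Interchanging $x$ and $x'$ shows that $\gamma:x\mapsto c_x$ preserves distances on $B(x_0,4L)$.

There are three points at distance 1 from $c_{x_0}$ and at distance 2 from each other, so $\bar x:=c_{x_0}$ is a vertex. Hence all the $c_x$ are vertices. By counting, $\gamma$ is an isomorphism onto $B(\bar x,4L)$. Also $\partial(\bar x,y_0)\le D$, because $y_0\in\Gamma_{x_0}$.

Now put $C'(u,v)=E(u,\gamma v)$ on $B(x_0,4L)$. It vanishes when $\partial(u,v)>D$, since $\Gamma_u\subseteq B(\gamma u,D)$. It satisfies (4) for walks in $B(x_0,4L-1)$. Applying (4) $D+1$ times shows that $\nabla C'=0$ on all non-backtracking walks in $B(x_0,3L)$. So the value of $C'$ on the ends of a directed path is unchanged when the path slides forwards or backwards within this ball.

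Any two directed paths of the same length $j\le D$ in $B(x_0,2L)$ are related by such slides. This is clear for $j=0$. For $j\ge1$, slide each path forwards $j$ steps, always moving away from $x_0$, and then backwards until it starts at $x_0$. Since $d\ge3$, two paths starting at $x_0$ slide backwards to a common path that enters $x_0$ through a third neighbour.

Hence $C'(u,v)$ depends only on $\partial(u,v)$ on $B(x_0,2L)$. It is nonzero there because $E(x_0,y_0)>0$. This proves the claim.

**Step 3: the matrices.** If $(x,\bar x)$ is $L$-aligned, its sequence is determined by $a_j=E(x,y)$ for $\partial(\bar x,y)=j\le D$. Put $E_j(x,\bar x)=a_j$ for such pairs, and let all other entries be 0. Replacing $\gamma$ by $\gamma^{-1}$ shows that $E_j$ is symmetric.

For an $L$-aligned pair, let $\Sigma(x,\bar x)$ be the set of $E$-neighbours of $x$ in $B(\bar x,L)$. It is a nonempty union of spheres about $\bar x$ of radius at most $D$, so its centre is $\bar x$. If $\Sigma(x,\bar x)$ and $\Sigma(x,\bar x')$ meet, then each contains the other, because $3D\le L$. Hence $\bar x=\bar x'$.

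It follows that $(\sum_jE_jA_j)(x,y)$ equals $E(x,y)$ if $y$ lies in some $\Sigma(x,\bar x)$, and equals 0 otherwise. If $x$ is good, the claim shows that these sets cover all $E$-neighbours of $x$. So the entries of $E-\sum E_jA_j$ are nonnegative and sum to at most $bnq^{-L}$. This proves (a).

The claim and the disjointness also show that every $L$-aligned pair $(x,\bar x)$ with $x$ good is $2L$-aligned.

**Step 4: traces.** For $j>L$, (b) follows from (3). For $m=0$ the trace is zero. So let $1\le j\le L$ and $m\ge1$.

A *chain* is a sequence $(x_0,\dots,x_m)$ whose consecutive pairs are $L$-aligned. Each vertex is aligned with at most $b$ vertices. The entries of $Q(z)$ have absolute value at most $b$ and vanish off the aligned pairs. It therefore suffices to show that at most $n^{1+o(1)}q^{-L}$ chains have $\partial(x_0,x_m)=j$.

At most $(m+1)b^mnq^{-L}$ chains contain a vertex that is not good. For any other chain, compose the $2L$-alignments to get an isomorphism $\gamma:B(x_0,2L)\to B(x_m,2L)$. For every $u$ at distance $L$ from $x_0$, the successive images of $u$ form a chain from $u$ to $\gamma u$.

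Suppose $\partial(x_0,x_m)=j$. For at least $(d-2)q^{L-1}\ge q^L/2$ choices of $u$, the concatenation of geodesics
$$u\to x_0\to x_m\to\gamma u$$
is non-backtracking, since at most two first steps from $x_0$ towards $u$ are excluded. This concatenation is then a geodesic, so $(u,\gamma u)$ determines $(x_0,x_m)$.

There are at most $nb^m$ chains altogether. Hence at most $2nb^mq^{-L}$ pairs $(x_0,x_m)$ arise in this way, and each is joined by at most $b^m$ chains. This proves (b). ∎

## 4. The spectrum inside a cluster

Let $P_i$ be the spectral projection of $A$ onto $\Theta_i$, and let $N_i$ be its rank. Put $N=\sum N_i\in\{n-1,n-2\}$. Define
$$w_i=\sigma_i\sum_{j<k,\ j\text{ even}}q^{-j}U_j(\theta_i).$$
Below, the constant $\kappa>0$ may decrease from line to line.

**Lemma 6.** *For $0\le m\le\sqrt\Lambda$,*
$$\operatorname{tr}(E^mP_i)=w_i\operatorname{tr}Q(\theta_i)^m+O(n^{1-\kappa}).$$

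*Proof.* Write $Q=Q(\theta_i)$, and let $\|\cdot\|_*$ be the trace norm. It is at most the sum of the absolute values of the entries. We have
$$(E-Q)P_i=\Big(E-\sum_jE_jA_j\Big)P_i+\sum_jE_j\big(F_j(A)-F_j(\theta_i)I\big)P_i .$$
By (1), (3), Lemma 4 and Markov's inequality, the last sum has operator norm at most $n^{-1/2+o(1)}$. With Proposition 5(a), this gives $\|(E-Q)P_i\|_*=O(n^{1-\kappa})$.

Since $E$ commutes with $P_i$,
$$(E^m-Q^m)P_i=\sum_{a<m}Q^a(E-Q)P_iE^{m-1-a}.$$
Hence $\operatorname{tr}(E^mP_i)=\operatorname{tr}(Q^mP_i)+O(n^{1-\kappa})$.

By (2), $|\ell_i|\le k^3$ on $[-2\sqrt q,2\sqrt q]$ and $|\ell_i(\pm d)|\le n^{1/2+o(1)}$. Markov's inequality shows that, on $\Theta$, the polynomial $\ell_i$ is within $n^{-1/2+o(1)}$ of the indicator of $\Theta_i$. Thus $\|P_i-\ell_i(A)\|_*\le n^{1/2+o(1)}$, and we may replace $P_i$ by $\ell_i(A)$. Finally,
$$\operatorname{tr}(Q^m\ell_i(A))=\sigma_i\sum_{j<k}q^{-j}U_j(\theta_i)\sum_{\substack{0\le h\le j\\ h\equiv j\ (2)}}\operatorname{tr}(Q^mA_h).$$
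The terms with $h=0$ give $w_i\operatorname{tr}Q^m$. By Proposition 5(b), the others total at most $k^3n^{1-\kappa}$ in absolute value. ∎

**Cluster sizes.** The generating function $\sum U_j(z)t^j=(1-zt+qt^2)^{-1}$, evaluated at $t=\pm1/q$, gives
$$w_i=\sigma_i\Big(\frac{qd}{d^2-\theta_i^2}+o(1)\Big).$$
The fraction lies in $[2/3,6]$. Also $k^{-3}\le\sigma_i\le6/k$. This follows from (2), using $|\sin j\varphi|\le j|\sin\varphi|$ and $\sin^2j\varphi+\sin^2(j+1)\varphi\ge\frac12\sin^2\varphi$.

Lemma 6 now gives $N_i=(1+O(n^{-\kappa}))w_in$, and
$$\frac{\operatorname{tr}(E^mP_i)}{N_i}=\frac{\operatorname{tr}Q(\theta_i)^m}{n}+O(n^{-\kappa})\qquad(m\le\sqrt\Lambda).\tag{6}$$

For $\varphi\in(0,\pi)$, put
$$i(\varphi)=\lceil k\varphi/\pi\rceil,\qquad z_\varphi=2\sqrt q\cos\varphi,\qquad f(\varphi)=kN_{i(\varphi)}/N .$$
Then $|\varphi-\varphi_{i(\varphi)}|=O(1/k)$. The functions $f$ have mean 1 and are uniformly bounded. By (2) and Lemma 4, they converge pointwise to
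$$f_\infty(\varphi)=\begin{cases}\dfrac{2k}{k+1}\sin^2\dfrac{i(\varphi)\pi}{k+1}&\text{if $k$ is constant},\\[2mm] \dfrac{2q(q+1)\sin^2\varphi}{(q-1)^2+4q\sin^2\varphi}&\text{if $q$ is constant},\\[2mm] 2\sin^2\varphi&\text{if }k,q\to\infty .\end{cases}$$
In each case $f_\infty$ is positive, has mean 1, and is **not constant**. The last property would fail for $k=2$.

**A coupling.** Choose $\varphi$ uniformly in $(0,\pi)$. Given $\varphi$, define:

- $\theta\in\Theta_{i(\varphi)}$, chosen with probability proportional to its multiplicity, and $\lambda=sH(\theta)$;
- $\mu$, a uniformly chosen eigenvalue of $Q(z_\varphi)$, counted with multiplicity.

Both $\lambda$ and $\mu$ lie in $[-b,b]$. Put $\delta=\Lambda^{-1/6}$.

**Lemma 7.** *These variables can be coupled so that $\mathbb P(|\lambda-\mu|>\delta\mid\varphi)\le\delta$ for all $\varphi$.*

*Proof.* Let $i=i(\varphi)$. By Jackson's theorem, a 1-Lipschitz function on $[-b,b]$ vanishing at 0 is within $O(b/\sqrt\Lambda)$ of a polynomial of degree at most $\sqrt\Lambda$. This polynomial is $O(b)$ on $[-1,1]$, so its coefficients have absolute sum at most $b\exp(O(\sqrt\Lambda))=n^{o(1)}$.

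By (6) and Kantorovich duality, the conditional law of $\lambda$ is therefore within Wasserstein distance $\Lambda^{-1/2+o(1)}$ of the eigenvalue distribution of $Q(\theta_i)$.

Bernstein's inequality gives $\|Q(\theta_i)-Q(z_\varphi)\|=O(bD/k)\le\Lambda^{-1+o(1)}$. The ordered eigenvalues of these matrices differ by no more than this. So the monotone coupling has $\mathbb E(|\lambda-\mu|\mid\varphi)\le\Lambda^{-1/2+o(1)}\le\delta^2$, and the lemma follows. ∎

Let $\mathbb P^*$ be the probability measure with density $f(\varphi)$ relative to $\mathbb P$. Under $\mathbb P^*$, each $\theta\in\Theta$ has probability $\operatorname{mult}(\theta)/N$.

## 5. Two consequences of integrality

**Lemma 8.** *Let $Y(z)$ be a symmetric matrix over $\mathbb Z[z]$, of any size, with $\|Y(z_\varphi)\|\le\Lambda^{o(1)}$ for all $\varphi$. Let $\xi$ be a uniformly chosen eigenvalue of $Y(z_\varphi)$, with $\varphi$ uniform. Then*
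$$\mathbb P(0<|\xi|\le\sqrt\delta)\le o(1)\,\mathbb P(\xi\ne0).$$

*Proof.* For all but finitely many real $z$, the product of the nonzero eigenvalues of $Y(z)$ is the value of one nonzero polynomial $\Delta\in\mathbb Z[z]$. Up to sign, $\Delta$ is the lowest nonzero coefficient of the characteristic polynomial.

Factoring $\Delta$ over $\mathbb C$ shows that $\int_0^\pi\log|\Delta(z_\varphi)|\,d\varphi\ge0$. Hence
$$0\le\mathbb E\big[1_{\xi\neq0}\log|\xi|\big]\le o(\log\Lambda)\,\mathbb P(\xi\neq0)-\tfrac1{12}\log\Lambda\cdot\mathbb P(0<|\xi|\le\sqrt\delta).\qquad∎$$

The set $\Theta$ consists of algebraic integers and is closed under conjugation. Conjugates have equal multiplicity. Call a distribution on $\Theta$ *invariant* if conjugates have equal probability.

Let $\vartheta,\vartheta'$ be independent, with possibly different invariant distributions. Discriminants of minimal polynomials, and resultants of distinct ones, are nonzero integers. Therefore
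$$\mathbb E\big[1_{\vartheta\ne\vartheta'}\log|\vartheta-\vartheta'|\big]\ge0.\tag{7}$$

Let $p$ be the probability that $\vartheta,\vartheta'$ are distinct and lie in the same cluster. On that event,
$$\log|\vartheta-\vartheta'|\le\log(2\omega)=(1-k+o(k))\log\sqrt q.\tag{8}$$
We always have $|\vartheta-\vartheta'|\le4\sqrt q$. So (7) and (8) give
$$kp\le\Pr(\vartheta\ne\vartheta')+o(1)\qquad\text{if }q\to\infty.\tag{9}$$

**Lemma 9.** $\ k\sum_{\theta\in\Theta}(\operatorname{mult}(\theta)/N)^2=\Omega(1)$.

*Proof.* Give $\vartheta$ and $\vartheta'$ the distribution $\operatorname{mult}/N$. We first show that $kp\le1+o(1)$. If $q\to\infty$, this follows from (9).

If $q$ is constant, the distribution converges weakly to a probability measure $\nu$ on $[-2\sqrt q,2\sqrt q]$. The probability of a common cluster is $O(1/k)=o(1)$. So for each fixed $t>0$, pairs from different clusters contribute at most
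$$\iint\max(\log|z-z'|,-t)\,d\nu\,d\nu+o(1)$$
to (7). Letting $t\to\infty$ and using the capacity bound, we see that they contribute at most $\log\sqrt q+o(1)$. Now (7) and (8) give $kp\le1+o(1)$.

On the other hand,
$$kp+k\Pr(\vartheta=\vartheta')=k\sum_i(N_i/N)^2=\mathbb Ef^2\longrightarrow\mathbb Ef_\infty^2>1,$$
because $f_\infty$ is not constant. ∎

## 6. Proof of Theorem 1

### A factor of high multiplicity

Take two copies $(\theta,\mu)$ and $(\theta',\mu')$ of the coupling, independent given $\varphi$. Since $f$ is bounded, Lemma 9 gives $\mathbb P(\theta=\theta')=\Omega(1)$. By Lemma 7, $\mathbb P(|\mu-\mu'|\le2\delta)=\Omega(1)$.

Lemma 8, applied to $Q(z)\otimes I-I\otimes Q(z)$, gives
$$\mathbb P(0<|\mu-\mu'|\le2\delta)=o(1).\tag{10}$$
Hence $\mathbb P(\mu=\mu')=\Omega(1)$.

Factor
$$\det(yI-Q(z))=\prod_aR_a(z,y)^{n_a},$$
where the $R_a\in\mathbb Z[z,y]$ are distinct, irreducible, and monic of degree $r_a$ in $y$. For all but finitely many $z$, the roots of $\prod_aR_a(z,\cdot)$ are distinct. Thus
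$$\mathbb P(\mu=\mu')=\sum_ar_a(n_a/n)^2\le\max_a n_a/n .$$
So some factor $R$, of degree $r$ in $y$, has exponent $\rho n$ with $\rho=\Omega(1)$. Since $r\rho\le1$, we may pass to a subsequence on which $r$ is constant.

The roots of $R(z,\cdot)$ are eigenvalues of $Q(z)$. For each graph they are $O(|z|^D)$ as $z\to\infty$, so the coefficient of $y^{r-t}$ in $R$ has degree at most $tD$ in $z$. By (3), we also have $|R|\le(2b)^r$ on $[-d,d]\times[-b,b]$.

### Transfer to the graph

Define the events
$$\mathcal A=\{R(\theta,\lambda)\ne0\},\qquad\mathcal B=\{R(z_\varphi,\mu)\ne0\}.$$
For almost all $\varphi$ we have $\mathbb P(\mathcal B\mid\varphi)=1-r\rho$. So $\mathcal B$ is independent of $\varphi$ under both $\mathbb P$ and $\mathbb P^*$.

By Lemma 4, $\theta=z_\psi$ for some $\psi$ with $|\psi-\varphi|=O(1/k)$. When $|\lambda-\mu|\le\delta$, Bernstein's inequality in the first variable and Markov's in the second give
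$$|R(\theta,\lambda)-R(z_\varphi,\mu)|\le\Lambda^{o(1)}(D/k+\delta)\le\sqrt\delta .$$
If exactly one of these two values is nonzero, its absolute value is then at most $\sqrt\delta$.

Apply Lemma 8 to $R(z,Q(z))$ and to the constant matrix $R(A,E)$. Since $f$ is bounded and $n-N\le2$, we obtain
$$\mathbb P^*(\mathcal A\triangle\mathcal B)\le2\delta+o(1)\big(\mathbb P^*(\mathcal A)+\mathbb P^*(\mathcal B)\big).\tag{11}$$
In particular $\mathbb P(\mathcal A\triangle\mathcal B)=o(1)$, because $f\to f_\infty>0$.

Let
$$\Theta^R=\{\theta\in\Theta:R(\theta,sH(\theta))=0\}.$$
This set is closed under conjugation. Since $D<k$, the polynomial $R(z,sH(z))$ has degree exactly $rk$. Hence $|\Theta^R|\le rk$.

**Lemma 10.** *All but $o(k)$ clusters $\Theta_i$ contain exactly $r$ elements of $\Theta^R$, each of multiplicity $(\rho+o(1))N_i$. The other clusters contain $o(k)$ elements of $\Theta^R$ in total.*

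*Proof.* For all $\varphi$ outside a set of measure $o(1)$, the following hold:

- each of the $r$ roots $y_1,\dots,y_r$ of $R(z_\varphi,\cdot)$ has multiplicity $\rho n$ in $Q(z_\varphi)$;
- these roots are more than $2\delta$ apart, by (10) and $\rho=\Omega(1)$;
- $\mathbb P(\mathcal A\triangle\mathcal B\mid\varphi)=o(1)$.

Fix such a $\varphi$. The $r$ events $\{\theta\in\Theta^R,\ |\lambda-y_a|\le\delta\}$ are disjoint. By Lemma 7, each differs from the corresponding event $\{\mu=y_a\}$ by conditional probability $o(1)$. So each has conditional probability $\rho+o(1)$.

Thus $k-o(k)$ clusters contain at least $r$ elements of $\Theta^R$. As $|\Theta^R|\le rk$, all but $o(k)$ of them contain exactly $r$, one for each event. Only $o(k)$ elements remain. ∎

If $k$ is constant, there are eventually no exceptional clusters.

### The contradiction

Fix $\tau$ with $1<\tau<\max f_\infty$ such that $\{f_\infty=\tau\}$ has measure zero. Let $V=\{\varphi:f_\infty(\varphi)>\tau\}$ and $\alpha=\mathbb P(\varphi\in V)>0$. Take $\tau$ so close to the maximum that:

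- if $k$ is constant, $V$ corresponds to the middle cluster for odd $k$ and the two middle clusters for even $k$, so that $\alpha\le1/2$;
- if $k\to\infty$, then $\alpha\le1/4$;
- if $q$ is constant, $\{z_\varphi:\varphi\in V\}$ is an interval of length less than $1/2$.

The set
$$Z=\{\theta\in\Theta^R:\operatorname{mult}(\theta)>\tau\rho N/k\}$$
is closed under conjugation, so the uniform distribution on $Z$ is invariant.

By Lemma 10 and $f\to f_\infty$, there is a set $\mathcal I\subseteq\{i(\varphi):\varphi\in V\}$ of $(\alpha+o(1))k$ indices such that
$$|Z\cap\Theta_i|=r\ \text{ and }\ N_i>\tau N/k\quad(i\in\mathcal I),\qquad|Z|=(r\alpha+o(1))k .$$

**Case 1: $q$ is constant.** Let $\vartheta,\vartheta'$ be independent and uniform on $Z$. With probability $1-o(1)$ they are distinct and at most $1/2$ apart. They are always at most $4\sqrt q$ apart. So the left side of (7) is at most $-\log2+o(1)$, a contradiction.

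**Case 2: $q\to\infty$ and $r\ge2$.** With the same choice of $\vartheta,\vartheta'$,
$$kp\ge\frac{k|\mathcal I|\,r(r-1)}{|Z|^2}\ge\frac1{2\alpha}-o(1).$$
If $k\to\infty$, this is at least $2-o(1)$. If $k$ is constant, it is at least $1-o(1)$, while $\Pr(\vartheta\neq\vartheta')\le1-1/(rk)$. Both contradict (9).

**Case 3: $q\to\infty$ and $r=1$.** Here $R=y-h(z)$, with $h\in\mathbb Z[z]$ of degree at most $D$. The matrix $h(A)$ vanishes on pairs at distance greater than $D$. By Lemma 3, $E$ is supported on such pairs and has no zero row. Hence $\operatorname{tr}\big((E-h(A))^2\big)\ge n$.

Since $\|E-h(A)\|\le2b$, this matrix has rank at least $n/(4b^2)$. Therefore $\mathbb P^*(\mathcal A)\ge\Lambda^{-o(1)}$, and (11) gives
$$\mathbb P^*(\mathcal A\triangle\mathcal B)=o(\mathbb P^*(\mathcal A)).$$
So $\mathbb P^*(\cdot\mid\mathcal A)$ and $\mathbb P^*(\cdot\mid\mathcal B)$ are within $o(1)$ in total variation. As $\mathcal B$ is independent of $\varphi$,
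$$\mathbb P^*(i(\varphi)\in\mathcal I\mid\mathcal A)=\sum_{i\in\mathcal I}N_i/N+o(1)\ge\tau\alpha-o(1).$$

Let $\vartheta$ be uniform on $Z$. Independently, choose $\vartheta'\in\Theta\setminus\Theta^R$ with probability proportional to its multiplicity. This is the law of $\theta$ under $\mathbb P^*(\cdot\mid\mathcal A)$. Both distributions are invariant, and always $\vartheta\neq\vartheta'$. Hence
$$kp\ge\frac{k}{|Z|}\big(\tau\alpha-o(1)\big)=\tau-o(1).$$
Since $\tau>1$, this contradicts (9).

All three cases are impossible, so Theorem 1 holds. ∎
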